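\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amstext,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\W}{\mathcal{W}}
\newcommand{\Zq}{\mathcal{Z}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\tr}{^{\mathsf{T}}}

\begin{document}

\title[Linear independence of multiple $q$-zeta values]{Exponentially many multiple $q$-zeta values are linearly independent at every algebraic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the values of the Schlesinger--Zudilin multiple $q$-zeta series at an algebraic number $q$ with $0<|q|<1$. We prove that the values of weight at most $k$ span a space of dimension at least $c_{q}\varphi^{2k/3}/k$ over $\mathbb{Q}(q)$, where $\varphi$ is the golden ratio and $c_{q}>0$ is explicit. The best lower bound previously known to us is cubic in $k$ and comes from Nesterenko's theorem on Eisenstein series. Since $\varphi^{2/3}=1.378\ldots$, these spaces are exponentially larger than the corresponding spaces of multiple zeta values, however close $q$ is to $1$. The main ingredient is a non-vanishing theorem for the moments of products of multiple harmonic $q$-sums.
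\end{abstract}

\maketitle

\section{Introduction}

For positive integers $k_{1},\ldots,k_{d}$ with $k_{d}\geq2$, the multiple zeta value (MZV) of weight $k_{1}+\cdots+k_{d}$ is
\[
\zeta(k_{1},\ldots,k_{d})=\sum_{0<m_{1}<\cdots<m_{d}}\frac{1}{m_{1}^{k_{1}}\cdots m_{d}^{k_{d}}}.
\]
Its $q$-analogue in the Schlesinger--Zudilin model ($q$MZV) is
\[
\zeta_{q}(k_{1},\ldots,k_{d})=\sum_{0<m_{1}<\cdots<m_{d}}\ \prod_{i=1}^{d}\left(\frac{q^{m_{i}}}{1-q^{m_{i}}}\right)^{k_{i}}\qquad(0<|q|<1),
\]
where now $k_{1},\ldots,k_{d-1}\geq0$ and $k_{d}\geq1$. The depth of this $q$MZV is $d$, and its weight is $\sum_{i}\max(k_{i},1)$.

Hirose and Sato \cite{HS} introduced the confluence relations among MZVs and conjectured that there are no others. The algebraic half of this conjecture is now a theorem. The confluence relations are equivalent to the associator relations by Furusho \cite{Furusho}, and they give all the relations among motivic MZVs by Brown's theorem \cite{Brown} and the recent proofs of the Deligne--Drinfeld conjecture \cite{OpenAI,Willwacher,HiroseDD}. Hirose \cite{HiroseQ} has also constructed confluence relations among $q$MZVs, and has given evidence that they are complete.

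The other half of such a conjecture is Diophantine: one has to show that the \emph{numbers} in question are linearly independent. This paper deals with that half for $q$MZVs. We fix an algebraic number $q$ with $0<|q|<1$ and put $K=\mathbb{Q}(q)$. Let $\Zq_{k}(q)\subset\mathbb{C}$ be the $K$-span of $1$ and the $q$MZVs of weight at most $k$. Let $\Zq_{k}^{+}(q)$ be the subspace obtained by using only indices with all $k_{i}\geq1$. Linear independence of power series in $q$ does not by itself bound the dimensions of these spaces. The main earlier results concern the Lambert series $\lambda_{s}(q)=\sum_{n\geq1}n^{s-1}q^{n}/(1-q^{n})\in\Zq_{s}^{+}(q)$:
\begin{itemize}
\item If $1/q$ is an integer greater than $1$, then $\lambda_{1}(q)$ is irrational (Erd\H{o}s \cite{Erdos}).
\item If $1/q$ is an integer, then the $\lambda_{s}(q)$ with odd $s\leq k$ span a $\mathbb{Q}$-vector space of dimension $\gg\sqrt{k}$ (Krattenthaler--Rivoal--Zudilin \cite{KRZ}).
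\item The numbers $\lambda_{2}(q),\lambda_{4}(q),\lambda_{6}(q)$ are algebraically independent (Nesterenko \cite{Nesterenko}). Counting monomials in them gives $\dim_{K}\Zq_{k}^{+}(q)\gg k^{3}$.
\end{itemize}
To our knowledge, no lower bound of more than polynomial growth was known for any algebraic $q$. Our main result is an exponential bound for all of them. Put $\varphi=(1+\sqrt{5})/2$.

\begin{thm}
\label{thm:main}Let $q$ be an algebraic number with $0<|q|<1$, and let $c_{q}>0$ be the constant \eqref{eq:cq}. For every $k\geq2$,
\[
\dim_{K}\Zq_{k}(q)\geq c_{q}\frac{\varphi^{2k/3}}{k}\qquad\text{and}\qquad\dim_{K}\Zq_{k}^{+}(q)\geq c_{q}\frac{2^{k/3}}{k}.
\]
\end{thm}

The same bounds follow for the spans over $\mathbb{Q}$. For comparison, the MZVs of weight at most $k$ span a space of dimension $O(1.325^{k})$ \cite{Terasoma,DG}, while $\varphi^{2/3}=1.378\ldots$. We also obtain polynomial bounds in bounded depth, and we show that depth proportional to $k$ is needed to span $\Zq_{k}(q)$ (Corollaries \ref{cor:depth} and \ref{cor:irreducible}).

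Theorem \ref{thm:main} falls short of determining all the relations. The dimension conjecture of Bachmann and K\"uhn \cite{BK} for the $q$-series has growth rate about $1.77$, and our method does not reach it. We also do not prove the conjecture of \cite{HS} itself, since linear independence does not pass to the limit $q\to1$.

The proof goes as follows. We take $N$ multiple harmonic $q$-sums $H_{w}(m)$ and consider sequences
\[
R(m)=\sum_{w}P_{w}(q^{m})H_{w}(m),
\]
where the $P_{w}$ are polynomials of degree at most $D$. By the stuffle product and the $q$-difference formulas for multiple $q$-polylogarithms, the moments $\sum_{m}q^{im}R(m)H_{w}(m)$ are linear forms in $q$MZVs. For $i\leq2D$ their logarithmic height has order $D^{2}$ times the depth. On the other hand, the number of free coefficients in $R$ is $N(D+1)$, and $N$ can be exponential in the weight. The box principle therefore gives a nonzero choice of the $P_{w}$ for which all the moments are as small as $\exp(-cN^{2/3}D^{2})$. The difficulty is that these moments might all vanish. We show that they never do, and in fact that their span always contains $1$. For this it is essential to let $w$ run over all $N$ words.

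The general scheme is that of Siegel \cite{Siegel}. The idea of obtaining many independent zeta values from a non-explicit auxiliary function and a Shidlovsky-type zero estimate is due to Fischler \cite{Fischler1,Fischler2}. The determinant argument in Section \ref{sec:nonvanishing} is a $q$-difference version of the one behind Shidlovsky's lemma; see \cite{BB} for differential equations and \cite{AMV} for $q$-difference equations. We prove the version that we need from scratch.

In Section \ref{sec:moments} we fix the algebraic settings and express the moments by $q$MZVs (Proposition \ref{prop:denominator}). In Section \ref{sec:nonvanishing} we prove the non-vanishing theorem (Theorem \ref{thm:nonvanishing}). In Section \ref{sec:bounds} we prove a general lower bound (Theorem \ref{thm:general}) and deduce Theorem \ref{thm:main}. Appendix \ref{sec:appendix} contains three elementary propositions used along the way.

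\subsection{Notations.}

The number $q$ and the field $K=\mathbb{Q}(q)$ are fixed throughout. We put
\[
u(x):=\frac{x}{1-x},\qquad u_{m}:=u(q^{m})\quad(m\geq1).
\]
For a polynomial $p$ with integer coefficients, $\|p\|$ is the sum of the absolute values of its coefficients. We regard $K(x)$ as a subfield of $K((x^{-1}))$. For $f\in K((x^{-1}))$ we write $\deg f$ for the largest exponent of $x$ in $f$, with $\deg0=-\infty$, and we put $f^{\tau}(x):=f(x/q)$. The degree of a vector or a matrix is the largest degree of its entries. The transpose of a matrix $A$ is $A\tr$.

\section{\label{sec:moments}Moments of multiple harmonic $q$-sums}

\subsection{Algebraic settings}

By a \emph{word} we mean a word $w=b_{k_{1}}\cdots b_{k_{d}}$ in the letters $b_{0},b_{1},b_{2},\ldots$. Its depth is $d$ and its weight is $\sum_{i}\max(k_{i},1)$. It is \emph{positive} if $b_{0}$ does not occur in it. The empty word is denoted by $\emptyset$. If $d\geq1$ and $k_{d}\geq1$, we put $\zeta_{q}(w):=\zeta_{q}(k_{1},\ldots,k_{d})$.

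\begin{defn}
For $w=b_{k_{1}}\cdots b_{k_{d}}$ and $m\geq0$, the \emph{multiple harmonic $q$-sum} is
\[
H_{w}(m):=\sum_{0<m_{1}<\cdots<m_{d}\leq m}u_{m_{1}}^{k_{1}}\cdots u_{m_{d}}^{k_{d}},\qquad H_{\emptyset}(m):=1.
\]
\end{defn}

Since the $u_{m}$ are bounded, $H_{w}(m)=O((m+1)^{d})$. We also have
\begin{equation}
H_{wb_{k}}(m)=H_{wb_{k}}(m-1)+u_{m}^{k}H_{w}(m-1)\qquad(m\geq1).\label{eq:Hrec}
\end{equation}

\begin{defn}
The stuffle product is the bilinear product defined by $w*\emptyset=\emptyset*w=w$ and
\[
vb_{i}*wb_{j}=(v*wb_{j})b_{i}+(vb_{i}*w)b_{j}+(v*w)b_{i+j}.
\]
\end{defn}

We extend all functions of words by linearity. Comparing the largest summation variables of the two factors gives the usual identity
\begin{equation}
H_{v}(m)H_{w}(m)=H_{v*w}(m).\label{eq:stuffle}
\end{equation}
The weight of a word occurring in $v*w$ is at most the sum of the weights of $v$ and $w$, and likewise for the depth. Such a word is positive if $v$ and $w$ are.

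\begin{defn}
A \emph{truncation} of a word $v$ is a word $wb_{j}$ such that, for some $k\geq j\geq1$, the word $wb_{k}$ is a prefix of $v$. Here $v$ counts as a prefix of itself.
\end{defn}

Truncation does not increase the weight or the depth, and it preserves positivity.

\subsection{Reduction of the moments to $q$MZVs}

For a word $v=b_{k_{1}}\cdots b_{k_{d}}$, an integer $J\geq1$ and $|z|<1$, put
\[
I_{J}(v):=\sum_{m\geq0}q^{Jm}H_{v}(m),\qquad\Li_{v}(z):=\sum_{0<m_{1}<\cdots<m_{d}}z^{m_{d}}u_{m_{1}}^{k_{1}}\cdots u_{m_{d}}^{k_{d}},
\]
with $\Li_{\emptyset}(z):=1$. If $k_{d}\geq1$, the second series also converges at $z=1$, with value $\zeta_{q}(v)$. The next lemma restates the $q$-difference formulas in \cite[Section 3.3]{HiroseQ}.

\begin{lem}
\label{lem:rec}For words $v,w$ and integers $J,k\geq1$, we have:
\begin{enumerate}
\item $(1-q^{J})I_{J}(v)=\Li_{v}(q^{J})$.
\item $\Li_{wb_{0}}(q^{J})=u_{J}\Li_{w}(q^{J})$.
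\item $\Li_{wb_{k}}(q^{J})=\zeta_{q}(wb_{k})-\sum_{i=1}^{J}\Li_{wb_{k-1}}(q^{i})$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), sum the geometric series in the largest variable. For (3), the identity $(1-q^{m})u_{m}=q^{m}$ gives
\[
\Li_{wb_{k}}(q^{i-1})-\Li_{wb_{k}}(q^{i})=\Li_{wb_{k-1}}(q^{i}).
\]
Now sum over $1\leq i\leq J$.
\end{proof}

\begin{lem}
\label{lem:reduction}Let $v=b_{k_{1}}\cdots b_{k_{d}}$ and $s=k_{1}+\cdots+k_{d}$. Then $\Li_{v}(q^{J})$ is a linear combination of $1$ and the $\zeta_{q}(v')$, where $v'$ runs over the truncations of $v$. Each coefficient has the form $p(u_{1},\ldots,u_{J})$, where $p$ has integer coefficients, total degree at most $d$, and $\|p\|\leq(J+1)^{s}$.
\end{lem}

\begin{proof}
We use induction on $s+d$, the empty word being trivial. If $k_{d}=0$, apply (2) of Lemma \ref{lem:rec}. If $k_{d}\geq1$, apply (3) and the inequality $1+J(J+1)^{s-1}\leq(J+1)^{s}$.
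\end{proof}

\begin{rem}
For example,
\begin{align*}
\Li_{b_{1}}(q^{J}) & =\zeta_{q}(1)-\sum_{i\leq J}u_{i},\\
\Li_{b_{2}}(q^{J}) & =\zeta_{q}(2)-J\zeta_{q}(1)+\sum_{i\leq J}(J+1-i)u_{i},\\
\Li_{b_{1}b_{1}}(q^{J}) & =\zeta_{q}(1,1)-\zeta_{q}(1)\sum_{i\leq J}u_{i}+\sum_{i\leq j\leq J}u_{i}u_{j}.
\end{align*}
\end{rem}

Put $\Delta_{J}:=\prod_{i=1}^{J}(1-q^{i})$. Note that $|\Delta_{J}|$ is bounded independently of $J$.

\begin{prop}
\label{prop:denominator}Let $v$ be a word of depth at most $d$ and weight at most $s$, and let $1\leq j\leq J$. Then $\Delta_{J}^{d+1}I_{j}(v)$ is a linear combination of $1$ and the $\zeta_{q}(v')$, where $v'$ runs over the truncations of $v$. Each coefficient has the form $p(q)$ with $p\in\mathbb{Z}[X]$ and
\[
\deg p\leq(d+1)\frac{J(J+1)}{2},\qquad\|p\|\leq2^{(d+1)J}(J+1)^{s}.
\]
\end{prop}

\begin{proof}
Let $i\leq J$. Each of $\Delta_{J}$, $\Delta_{J}u_{i}$ and $\Delta_{J}/(1-q^{i})$ is the value at $q$ of a polynomial $p\in\mathbb{Z}[X]$ with $\deg p\leq J(J+1)/2$ and $\|p\|\leq2^{J}$. For $r\leq d$, the number $\Delta_{J}^{d+1}u_{i_{1}}\cdots u_{i_{r}}/(1-q^{j})$ is a product of $d+1$ such factors. Thus the claim follows from (1) of Lemma \ref{lem:rec} and Lemma \ref{lem:reduction}.
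\end{proof}

\section{\label{sec:nonvanishing}Non-vanishing of the moments}

From now on, $\W$ is a finite nonempty set of words which is \emph{prefix-closed}, that is, $wb_{k}\in\W$ implies $w\in\W$. In particular $\emptyset\in\W$. Put $N:=\#\W$. Vectors and matrices are indexed by $\W$, and $e_{w}$ denotes the unit row vector of index $w$.

\begin{defn}
For a row vector $P=(P_{w})_{w\in\W}\in K[x]^{N}$, put
\[
R_{P}(m):=\sum_{w\in\W}P_{w}(q^{m})H_{w}(m),\qquad\ell_{i,w}(P):=\sum_{m\geq0}q^{im}R_{P}(m)H_{w}(m)\quad(i\geq1,\ w\in\W).
\]
\end{defn}

If $P_{v}=\sum_{j}c_{v,j}x^{j}$, then \eqref{eq:stuffle} gives
\begin{equation}
\ell_{i,w}(P)=\sum_{v\in\W}\sum_{j}c_{v,j}I_{i+j}(v*w).\label{eq:ell}
\end{equation}
The aim of this section is to show that, when $P\neq0$, a small number of the $\ell_{i,w}(P)$ already span a space containing $1$.

\subsection{A $q$-difference equation for the moments}

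Let $A=A(x)$ be the $N\times N$ matrix with rows
\[
e_{\emptyset}A=e_{\emptyset},\qquad e_{wb_{k}}A=e_{wb_{k}}+u(x)^{k}e_{w}.
\]
It is unipotent, so the entries of both $A$ and $A^{-1}$ are polynomials in $u(x)$. In particular $\deg A^{\pm1}\leq0$. Let $h(m)$ be the column vector $(H_{w}(m))_{w\in\W}$. Then \eqref{eq:Hrec} reads $h(m)=A(q^{m})h(m-1)$ for $m\geq1$.

Let $\sigma:\mathbb{C}\to K$ be a $K$-linear map with $\sigma(1)=1$. We define a matrix $F$ over $K((x^{-1}))$ by
\[
F_{v,w}(x):=\sum_{J\geq1}\sigma\bigl(I_{J}(v*w)\bigr)x^{-J}\qquad(v,w\in\W).
\]

\begin{prop}
\label{prop:difference}Put $\Psi:=F-AF^{\tau}A\tr$. There is an integer $s_{0}\geq1$, depending only on $\W$, such that $(x-1)^{s_{0}}\Psi$ has entries in $K[x]$. Moreover $\Psi_{\emptyset,\emptyset}=1/(x-1)$.
\end{prop}

\begin{proof}
We first work without $\sigma$. Put $Z(m):=h(m)h(m)\tr$ and, for $|x|>1$,
\[
\widetilde{F}(x):=\sum_{m\geq0}Z(m)\frac{q^{m}}{x-q^{m}}=\sum_{J\geq1}x^{-J}\sum_{m\geq0}q^{Jm}Z(m).
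\]
By \eqref{eq:stuffle}, the matrix $F$ is obtained by applying $\sigma$ to the coefficients of $\widetilde{F}$. Note that
\[
\widetilde{F}(x/q)=\sum_{m\geq1}Z(m-1)\frac{q^{m}}{x-q^{m}}.
\]
For a matrix $Y$, write $A(x)YA(x)\tr=\sum_{k=0}^{s_{0}}u(x)^{k}C_{k}(Y)$, where $s_{0}\geq1$ and the linear maps $C_{k}$ depend only on $\W$. Then $Z(m)=\sum_{k}u_{m}^{k}C_{k}(Z(m-1))$ for $m\geq1$. From $u(y)-u(x)=(y-x)/((1-x)(1-y))$ we get
\[
\bigl(u_{m}^{k}-u(x)^{k}\bigr)\frac{q^{m}}{x-q^{m}}=\frac{1}{x-1}\sum_{j=0}^{k-1}u_{m}^{k-j}u(x)^{j}.
\]
Therefore
\[
\widetilde{F}(x)-A(x)\widetilde{F}(x/q)A(x)\tr=\frac{1}{x-1}\Bigl(Z(0)+\sum_{0\leq j<k\leq s_{0}}u(x)^{j}\sum_{m\geq1}u_{m}^{k-j}C_{k}(Z(m-1))\Bigr).
\]
The sums over $m$ converge because $k-j\geq1$. Hence the right-hand side, multiplied by $(x-1)^{s_{0}}$, has entries in $\mathbb{C}[x]$.

Now expand in $x^{-1}$ and apply $\sigma$ to the coefficients. This operation commutes with $\tau$ and with multiplication by elements of $K((x^{-1}))$, and it maps $\mathbb{C}[x]$ to $K[x]$. This proves the first claim. For the second, $\sigma(1)=1$ gives $F_{\emptyset,\emptyset}=\sum_{J\geq1}x^{-J}/(1-q^{J})$. Since $e_{\emptyset}A=e_{\emptyset}$,
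\[
\Psi_{\emptyset,\emptyset}=F_{\emptyset,\emptyset}-F_{\emptyset,\emptyset}^{\tau}=\sum_{J\geq1}x^{-J}=\frac{1}{x-1}.\qedhere
\]
\end{proof}

\subsection{Stable subspaces}

\begin{defn}
For row vectors $P,Q\in K(x)^{N}$, put
\[
\theta(P):=P^{\tau}A^{-1},\qquad\Theta(P,Q):=\bigl(P^{\tau}A^{-1},\ Q^{\tau}A\tr+P^{\tau}A^{-1}\Psi\bigr),
\]
and $\mathrm{rem}(P,Q):=PF-Q\in K((x^{-1}))^{N}$.
\end{defn}

The map $\Theta$ is chosen so that
\begin{equation}
\mathrm{rem}(\Theta(P,Q))=P^{\tau}A^{-1}(F-\Psi)-Q^{\tau}A\tr=\mathrm{rem}(P,Q)^{\tau}A\tr.\label{eq:rem}
\end{equation}
The maps $\theta$, $\Theta$ and $Q\mapsto Q^{\tau}A\tr$ are bijective, and semilinear with respect to the automorphism $\tau$ of $K(x)$. They therefore preserve dimensions. In particular, if one of them maps a $K(x)$-subspace into itself, it maps that subspace onto itself.

\begin{lem}
\label{lem:socle}Every nonzero $\theta$-stable subspace of $K(x)^{N}$ contains $e_{\emptyset}$.
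\end{lem}

\begin{proof}
Order $\W$ totally so that words of smaller depth come first. The leading word of a vector $P\neq0$ is the largest $v$ with $P_{v}\neq0$. In the given subspace, choose $P\neq0$ whose leading word $v$ is as small as possible, and normalize it by $P_{v}=1$. Since $A^{-1}$ is unipotent and triangular, the coordinates of $\theta(P)-P$ of index $\geq v$ vanish. By minimality $\theta(P)=P$. This means $P^{\tau}=PA$, or
\begin{equation}
P_{w}(x/q)-P_{w}(x)=\sum_{k:\,wb_{k}\in\W}P_{wb_{k}}(x)u(x)^{k}\qquad(w\in\W).\label{eq:fixed}
\end{equation}
Let $d$ be the depth of $v$. For $w$ of depth $d$ the right-hand side vanishes, so $P_{w}$ is constant by Proposition \ref{prop:telescope}. Suppose that $d\geq1$, and write $v=wb_{k}$. For this $w$, the right-hand side of \eqref{eq:fixed} is a polynomial in $u(x)$ with constant coefficients, and the coefficient of $u(x)^{k}$ is $1$. This contradicts Proposition \ref{prop:telescope}. Thus $d=0$ and $P=e_{\emptyset}$.
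\end{proof}

\begin{prop}
\label{prop:stable}Let $\mathcal{M}\subset K(x)^{N}\oplus K(x)^{N}$ be a $\Theta$-stable subspace whose projection to the first summand is nonzero. Then $\mathcal{M}$ contains $0\oplus K(x)^{N}$.
\end{prop}

\begin{proof}
Put $\mathcal{M}_{0}:=\{Q\mid(0,Q)\in\mathcal{M}\}$, and suppose that $\mathcal{M}_{0}\neq K(x)^{N}$. The map $Q\mapsto Q^{\tau}A\tr$ sends $\mathcal{M}_{0}$ onto itself, and
\[
\theta(P)\,(Q^{\tau}A\tr)\tr=(PQ\tr)^{\tau}.
\]
Hence the nonzero subspace $\{P\mid PQ\tr=0\text{ for all }Q\in\mathcal{M}_{0}\}$ is $\theta$-stable. By Lemma \ref{lem:socle} it contains $e_{\emptyset}$. In other words, $Q_{\emptyset}=0$ for every $Q\in\mathcal{M}_{0}$.

The projection of $\mathcal{M}$ to the first summand is also nonzero and $\theta$-stable. By Lemma \ref{lem:socle} again, $(e_{\emptyset},Q)\in\mathcal{M}$ for some $Q$. Then
\[
\Theta(e_{\emptyset},Q)-(e_{\emptyset},Q)=(0,\ Q^{\tau}A\tr+e_{\emptyset}\Psi-Q)\in\mathcal{M}.
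\]
The coordinate of index $\emptyset$ of the second component must vanish. By Proposition \ref{prop:difference}, this says
\[
Q_{\emptyset}(x/q)-Q_{\emptyset}(x)=-\frac{1}{x-1}=1+u(x),
\]
which contradicts Proposition \ref{prop:telescope}.
\end{proof}

\subsection{The non-vanishing theorem}

\begin{thm}
\label{thm:nonvanishing}There is an integer $D_{0}$, depending only on $\W$, with the following property. Let $D>D_{0}$, and let $P\in K[x]^{N}$ be nonzero with $\deg P\leq D$. Then $1$ belongs to the $K$-span of the numbers
\[
\ell_{i,w}(P)\qquad(1\leq i\leq2D,\ w\in\W).
\]
\end{thm}

\begin{proof}
Suppose that $1$ is not in this span. Then there is a $K$-linear map $\sigma:\mathbb{C}\to K$ with $\sigma(1)=1$ which kills all these numbers. We use $F$, $\Psi$ and $\Theta$ for this $\sigma$, and show that $D$ is bounded in terms of $\W$.

By \eqref{eq:ell}, for $i\geq1$ the coefficient of $x^{-i}$ in $(PF)_{w}$ is $\sigma(\ell_{i,w}(P))$. Let $Q\in K[x]^{N}$ be the polynomial part of $PF$. Then $\deg\mathrm{rem}(P,Q)\leq-2D$. Put $(P_{i},Q_{i}):=\Theta^{i}(P,Q)$ for $i\geq0$. Since $\deg A^{\pm1}\leq0$, the definition of $\Theta$ and \eqref{eq:rem} give
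\begin{equation}
\deg P_{i}\leq D,\qquad\deg\mathrm{rem}(P_{i},Q_{i})\leq-2D.\label{eq:degrees}
\end{equation}

Let $\mathcal{M}$ be the $K(x)$-span of all the $(P_{i},Q_{i})$, and let $\mu\leq2N$ be its dimension. If $(P_{i},Q_{i})$ lies in the span of its predecessors, that span is $\Theta$-stable and so equals $\mathcal{M}$. Hence the $(P_{i},Q_{i})$ with $0\leq i<\mu$ form a basis of $\mathcal{M}$. Let $\mathbf{P}$ and $\mathbf{Q}$ be the $\mu\times N$ matrices whose rows are these $P_{i}$ and $Q_{i}$, and let $\mu'\leq N$ be the rank of $\mathbf{P}$. By Proposition \ref{prop:stable},
\[
\mu=\mu'+N.
\]
Let $\mathbf{P}'$ consist of $\mu'$ columns of $\mathbf{P}$ which span its column space. The matrix $(\mathbf{P}'\mid\mathbf{Q})$ is square and has the same rank as $(\mathbf{P}\mid\mathbf{Q})$, namely $\mu$. Thus
\[
\Omega:=\det(\mathbf{P}'\mid\mathbf{Q})\in K(x)
\]
is nonzero. We bound its degree from both sides.

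The columns of $\mathbf{P}F$ are $K((x^{-1}))$-linear combinations of those of $\mathbf{P}'$. Hence $\Omega=\det(\mathbf{P}'\mid\mathbf{Q}-\mathbf{P}F)$, and \eqref{eq:degrees} gives
\[
\deg\Omega\leq\mu'D-2ND\leq-ND.
\]

By Proposition \ref{prop:difference}, there is an integer $s$ depending only on $\W$ such that $(x-1)^{s}$ is a common denominator of $A$, $A^{-1}$ and $A^{-1}\Psi$. By induction on $i$, the polynomial $\prod_{j=0}^{i-1}(x-q^{j})^{s}$ is a common denominator of $P_{i}$ and $Q_{i}$. So each of the at most $2N$ rows of $(\mathbf{P}'\mid\mathbf{Q})$ has a common denominator of degree at most $2Ns$. Since $\Omega\neq0$,
\[
\deg\Omega\geq-4N^{2}s.
\]
Therefore $D\leq4Ns$, and we can take $D_{0}=4Ns$.
\end{proof}

\section{\label{sec:bounds}Lower bounds for the dimension}

In this section we assume $\W\neq\{\emptyset\}$, and we let $l\geq1$ be the largest depth of a word in $\W$. The set $\W$ is fixed and $D$ tends to infinity. The implied constants may depend on $q$ and $\W$, but on nothing else.

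Fix a positive integer $a$ such that $aq$ is an algebraic integer. Let $\varrho$ be the maximum of $1$ and the absolute values of the conjugates of $q$. We put
\begin{equation}
\eta:=\log\frac{1}{|q|},\qquad\kappa:=\log(a\varrho),\qquad c_{q}:=\frac{\eta^{1/3}}{8[K:\mathbb{Q}](1+14\kappa)},\label{eq:cq}
\end{equation}
and $E:=\eta^{1/3}N^{2/3}/4$.

\subsection{Construction of small moments}

\begin{prop}
\label{prop:small}For every sufficiently large $D$, there is a nonzero $P\in\mathbb{Z}[x]^{N}$ with $\deg P\leq D$, whose coefficients have absolute value at most $\exp(lD^{2})$, such that
\[
|\ell_{i,w}(P)|\leq\exp\bigl((l-E)D^{2}+O(D)\bigr)\qquad(i\geq1,\ w\in\W).
\]
\end{prop}

\begin{proof}
Put $\beta:=(N/8\eta)^{1/3}$, so that $\eta\beta^{2}=E$. Put $M:=\lceil\beta D\rceil$ and $T:=\lfloor\exp(lD^{2})\rfloor$. With the functions $g_{w,r}$ of Proposition \ref{prop:expansion}, extended by zero for $r$ larger than the depth of $w$, we have
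\[
R_{P}(m)=\sum_{r=0}^{l}m^{r}G_{r}(q^{m}),\qquad G_{r}(x):=\sum_{w\in\W}P_{w}(x)g_{w,r}(x).
\]
The $G_{r}$ are holomorphic in a neighborhood of the closed unit disc. Write $G_{r}(x)=\sum_{j\geq0}G_{r,j}x^{j}$. We consider the following $(l+2)M$ complex linear forms in the coefficients of $P$:
\begin{equation}
R_{P}(m)\quad(0\leq m<M),\qquad G_{r,j}\quad(0\leq r\leq l,\ 0\leq j<M).\label{eq:forms}
\end{equation}
Suppose that $\deg P\leq D$ and that the coefficients of $P$ have absolute value at most $T$. Then $|G_{r}(x)|=O(DT)$ for $|x|\leq1$. By Cauchy's inequality, there is a number $B=D^{O(1)}$ such that the forms \eqref{eq:forms}, and also the $G_{r,j}$ with $j\geq M$, have absolute value at most $BT$.

Divide $[-BT,BT]$ into $\lceil|q|^{-M^{2}}\rceil$ intervals of equal length. We classify the vectors $P$ by the intervals which contain the real and imaginary parts of \eqref{eq:forms}. Since $2(l+2)\leq6l$, the number of classes is at most
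\[
\bigl(2|q|^{-M^{2}}\bigr)^{6lM}=\exp\bigl(6l\eta\beta^{3}D^{3}+O(D^{2})\bigr)=\exp\Bigl(\frac{3}{4}NlD^{3}+O(D^{2})\Bigr).
\]
The number of $P$ with $\deg P\leq D$ and coefficients in $\{0,1,\ldots,T\}$ is $(T+1)^{N(D+1)}\geq\exp(NlD^{3})$. For large $D$, two of them lie in the same class. Let $P\neq0$ be their difference. Its coefficients have absolute value at most $T$, and the forms \eqref{eq:forms} have absolute value at most $3BT|q|^{M^{2}}$.

For $m\geq M$ we deduce
\[
|G_{r}(q^{m})|\leq3MBT|q|^{M^{2}}+BT\sum_{j\geq M}|q|^{mj}\leq\Bigl(3M+\frac{1}{1-|q|}\Bigr)BT|q|^{M^{2}}.
\]
Together with the bound for $m<M$, this gives
\[
|R_{P}(m)|\leq D^{O(1)}\,T|q|^{M^{2}}(m+1)^{l}\qquad(m\geq0).
\]
Now $T|q|^{M^{2}}\leq\exp((l-E)D^{2})$ and $\sum_{m}|q|^{m}(m+1)^{2l}<\infty$. Thus the proposition follows.
\end{proof}

\subsection{The bound for a prefix-closed set of words}

\begin{defn}
Let $\Xi(\W)$ be the finite set consisting of $1$ and the numbers $\zeta_{q}(v')$, where $v'$ is a truncation of a word occurring in $v*w$ for some $v,w\in\W$. Let $\Zq(\W)$ be its $K$-span.
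\end{defn}

\begin{thm}
\label{thm:general}Let $\W$ be a finite prefix-closed set of $N$ words, of largest depth $l\geq1$. Then
\[
\dim_{K}\Zq(\W)\geq c_{q}\frac{N^{2/3}}{l}.
\]
\end{thm}

\begin{proof}
Let $\omega_{1},\ldots,\omega_{[K:\mathbb{Q}]}$ be a $\mathbb{Z}$-basis of the ring of integers $\mathcal{O}$ of $K$. Let $\Lambda\subset\mathbb{C}$ be the $\mathbb{Z}$-module generated by the $\omega_{j}\xi$ with $\xi\in\Xi(\W)$. It contains $1$, and it is free of rank
\[
\nu:=[K:\mathbb{Q}]\dim_{K}\Zq(\W).
\]
Fix a $\mathbb{Z}$-basis of $\Lambda$. None of these choices depends on $D$.

Let $D$ be large and take $P$ as in Proposition \ref{prop:small}. Put
\[
t:=(2l+1)\frac{3D(3D+1)}{2}\leq14lD^{2}+O(D)
\]
and
\[
y_{i,w,j}:=\omega_{j}\,a^{t}\Delta_{3D}^{2l+1}\,\ell_{i,w}(P)\qquad(1\leq i\leq2D,\ w\in\W,\ 1\leq j\leq[K:\mathbb{Q}]).
\]
We apply Proposition \ref{prop:denominator} to the terms of \eqref{eq:ell}, with $J=3D$ and $d=2l$. It gives
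\[
y_{i,w,j}=\sum_{\xi\in\Xi(\W)}\omega_{j}a^{t}p_{\xi}(q)\,\xi,
\]
where $p_{\xi}\in\mathbb{Z}[X]$, $\deg p_{\xi}\leq t$ and $\|p_{\xi}\|\leq\exp(lD^{2}+O(D))$.

Put $\gamma:=l(1+14\kappa)$. The number $\omega_{j}a^{t}p_{\xi}(q)$ lies in $\mathcal{O}$, and all its conjugates are $O((a\varrho)^{t}\|p_{\xi}\|)$. Its coordinates in the basis of $\mathcal{O}$ therefore satisfy a bound of the same form. Hence $y_{i,w,j}\in\Lambda$, and its coordinates in the fixed basis of $\Lambda$ have absolute value at most $\exp(\gamma D^{2}+O(D))$. Since $\Delta_{3D}$ is bounded and $\log a\leq\kappa$, Proposition \ref{prop:small} also gives
\[
|y_{i,w,j}|\leq\exp\bigl((\gamma-E)D^{2}+O(D)\bigr).
\]

By Theorem \ref{thm:nonvanishing}, the number $1$ is in the $\mathbb{Q}$-span of the $y_{i,w,j}$. So Proposition \ref{prop:criterion} yields
\[
1\leq\exp\bigl((\nu\gamma+\gamma-E)D^{2}+O(D)\bigr).
\]
Letting $D\to\infty$, we get $(\nu+1)\gamma\geq E$. As $\nu\geq1$, it follows that $\nu\geq E/(2\gamma)$, which is the claim.
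\end{proof}

\subsection{Proof of the main theorem and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $n:=\lfloor k/2\rfloor\geq1$, and let $\W$ be the set of all words of weight at most $n$. It is prefix-closed, its largest depth is $l=n$, and $\Zq(\W)\subset\Zq_{k}(q)$. There are two letters of weight $1$ and one letter of each larger weight. Hence $N$ is the coefficient of $X^{n}$ in
\[
\frac{1}{1-X}\cdot\frac{1}{1-X-\frac{X}{1-X}}=\frac{1}{(1-\varphi^{2}X)(1-\varphi^{-2}X)},
\]
and so $N\geq\varphi^{2n}\geq\varphi^{k-1}$. Since $l\leq k/2$ and $\varphi^{2/3}<2$, Theorem \ref{thm:general} gives the first inequality.

For the second, let $\W$ be the set of positive words of weight at most $n$. Then $\Zq(\W)\subset\Zq_{k}^{+}(q)$, $l=n$ and $N=2^{n}\geq2^{(k-1)/2}$. We conclude in the same way.
\end{proof}

\begin{cor}
\label{cor:depth}Let $d\geq1$ and $k\geq2d$. The number $1$ and the $q$MZVs with positive entries, weight at most $k$ and depth at most $2d$ span a $K$-vector space of dimension at least
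\[
\frac{c_{q}}{d}\binom{\lfloor k/2\rfloor}{d}^{2/3}.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:general} to the set of positive words of weight at most $\lfloor k/2\rfloor$ and depth at most $d$. Exactly $\binom{\lfloor k/2\rfloor}{d}$ of them have depth $d$.
\end{proof}

\begin{cor}
\label{cor:irreducible}For every sufficiently large $k$, there is a $q$MZV of weight at most $k$ which is not a $K$-linear combination of the following numbers taken together:
\begin{enumerate}
\item the $q$MZVs of weight at most $k$ and depth at most $k/12$;
\item the products $\zeta_{q}(s_{1})\cdots\zeta_{q}(s_{r})$ with $r\geq0$ and $s_{1}+\cdots+s_{r}\leq k^{2}/100$;
\item the MZVs of weight at most $k$.
\end{enumerate}
\end{cor}

\begin{proof}
There are at most $\binom{k+d}{d}\leq(k+d)^{k+d}k^{-k}d^{-d}$ words of depth $d$ and weight at most $k$. This bound increases with $d$, and $\frac{13}{12}\log\frac{13}{12}+\frac{1}{12}\log12<0.294$. So there are $O(e^{0.3k})$ numbers in (1).

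An integer $s$ has at most $\exp(\pi\sqrt{2s/3})$ partitions, and $\pi\sqrt{2/3}/10<0.26$. So there are $O(e^{0.3k})$ numbers in (2).

By \cite{Terasoma,DG}, the MZVs of weight $s$ span a $\mathbb{Q}$-vector space whose dimension is at most the coefficient of $X^{s}$ in $1/(1-X^{2}-X^{3})$. So the numbers in (3) span a space of dimension $O(1.325^{k})=O(e^{0.3k})$.

Since $\frac{2}{3}\log\varphi>0.32$, the claim follows from Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{\label{sec:appendix}Proofs of three auxiliary propositions}

\begin{prop}
\label{prop:telescope}Let $f\in\mathbb{C}(x)$ and $p\in\mathbb{C}[X]$ satisfy $f(x/q)-f(x)=p(u(x))$. Then $p=0$ and $f$ is constant.
\end{prop}

\begin{proof}
Suppose that $f$ has a pole $\alpha\in\mathbb{C}^{\times}$. Let $j_{0}$ and $j_{1}$ be the least and the greatest integers $j$ such that $\alpha q^{j}$ is a pole of $f$. Then $f(x/q)-f(x)$ has poles at the two distinct points $\alpha q^{j_{0}}$ and $\alpha q^{j_{1}+1}$. This is impossible, since $p(u(x))$ has no pole other than $1$.

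Hence $f=\sum_{j}f_{j}x^{j}$ is a Laurent polynomial, and $p(u(x))=\sum_{j}(q^{-j}-1)f_{j}x^{j}$. This function has no pole at $1$, so $p$ is constant. Its constant term vanishes, so $p=0$. Thus $f_{j}=0$ for all $j\neq0$.
\end{proof}

\begin{prop}
\label{prop:expansion}For every word $w$ of depth $d$, there are functions $g_{w,0},\ldots,g_{w,d}$, holomorphic on $|x|<|q|^{-1}$, such that
\[
H_{w}(m)=\sum_{r=0}^{d}m^{r}g_{w,r}(q^{m})\qquad(m\geq0).
\]
\end{prop}

\begin{proof}
The claim is clear for $w=\emptyset$. Assume it for $w$, and let $k\geq0$. The functions $u(x)$ and $g_{w,r}(x/q)$ are holomorphic on $|x|<1$. So there are functions $f_{r}$, holomorphic on $|x|<1$, with
\[
u_{m}^{k}H_{w}(m-1)=\sum_{r=0}^{d}m^{r}f_{r}(q^{m})\qquad(m\geq1).
\]
Put $\widetilde{f}_{r}:=f_{r}-f_{r}(0)$ and
\[
S(m):=\sum_{r=0}^{d}\Bigl(f_{r}(0)\sum_{j=1}^{m}j^{r}-\sum_{j\geq1}(m+j)^{r}\widetilde{f}_{r}(q^{m+j})\Bigr)\qquad(m\geq0).
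\]
The sum $\sum_{j=1}^{m}j^{r}$ is a polynomial in $m$ of degree $r+1$. For every $s\geq0$, the series $\sum_{j\geq1}j^{s}\widetilde{f}_{r}(q^{j}x)$ converges locally uniformly on $|x|<|q|^{-1}$, because $\widetilde{f}_{r}(0)=0$. Expanding $(m+j)^{r}$, we see that $S(m)$ has the required shape with $d+1$ in place of $d$.

Finally, $S(m)-S(m-1)=u_{m}^{k}H_{w}(m-1)$ for $m\geq1$. By \eqref{eq:Hrec}, we have $H_{wb_{k}}(m)=S(m)-S(0)$.
\end{proof}

\begin{prop}
\label{prop:criterion}Let $\Lambda\subset\mathbb{C}$ be a free $\mathbb{Z}$-module of rank $\nu$ with a fixed basis, and assume $1\in\Lambda$. Let $Y\subset\Lambda$ be a set whose $\mathbb{Q}$-span contains $1$. Suppose that $|y|\leq\varepsilon$ for all $y\in Y$, and that the coordinates of $1$ and of all $y\in Y$ have absolute value at most $X$. Then
\[
1\leq\nu\cdot\nu!\,X^{\nu}\varepsilon.
\]
\end{prop}

\begin{proof}
Note that $X\geq1$. Choose a basis $y_{1},\ldots,y_{r}\in Y$ of the $\mathbb{Q}$-span of $Y$, so that $r\leq\nu$. Write $1=\sum_{j}\alpha_{j}y_{j}$ with $\alpha_{j}\in\mathbb{Q}$. Choose $r$ coordinates on which the $y_{j}$ have nonzero determinant. By Cramer's rule, each $\alpha_{j}$ is the quotient of an $r\times r$ determinant with entries of absolute value at most $X$ by a nonzero integer. Hence $|\alpha_{j}|\leq\nu!\,X^{\nu}$, and the claim follows from $1\leq\sum_{j}|\alpha_{j}||y_{j}|$.
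\end{proof}

\end{document}
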